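# On the intersections of algebraic and exponential varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** Zilber's exponential-algebraic closedness conjecture predicts when an algebraic variety $V\subset\mathbb C^n\times(\mathbb C\setminus0)^n$ meets the graph of the exponential map. We prove it, with Zariski density of the solutions, when the predicted dimension inequalities hold fibre by fibre, apart from one explicit configuration called a twisted cylinder. Apart from that configuration, this covers all free rotund products $X\times W$ of dimension $n$. No genericity of the coefficients is assumed. For systems without square subsystems we obtain a result that is uniform in the degree, and a power lower bound for the number of solutions.

**Contents.** 1. Introduction. 2. Consequences of Ax's Theorem. 3. Degenerations at Infinity. 4. Intersections with Tropical Varieties. 5. Simple Varieties. 6. Proofs of Theorems from §1.

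## 1. Introduction

### 1.1. Exponential Varieties

Let $T=(\mathbb C\setminus0)^n$. An exponential variety in the sense of Kazarnovskii [K] is a set $\{z\in L: e^z\in W\}$, where $L\subset\mathbb C^n$ is linear and $W\subset T$ is algebraic. We replace $L$ by an algebraic variety and allow $W$ to depend on $z$. Thus we study $V\cap\Gamma$, where $\Gamma=\{w=e^z\}$ and $V\subset\mathbb C^n\times T$ is irreducible of dimension $n$. We use the following notation.

- $z_m=\sum m_iz_i$ and $w^m=\prod w_i^{m_i}$ for $m\in\mathbb Z^n$.
- For a subspace $Q\subset\mathbb Q^n$, the index $Q$ denotes the projection given by a basis of $Q\cap\mathbb Z^n$, or the Zariski closure of an image under it.
- $X$ is the closure of the projection of $V$ to $\mathbb C^n$, and $W$ is a component of the geometric generic fibre of $V\to X$.
- $k=\dim X=\operatorname{codim}W$.

### 1.2. Zilber's Conjecture

The variety $V$ is *rotund* if $\dim V_Q\ge\dim Q$ for all $Q$. It is *additively free* if no $z_m$ with $m\ne0$ is constant on it, and *free* if the same also holds for the $w^m$. Zilber [Z] conjectured that free rotund varieties meet $\Gamma$. By Bays and Kirby [BK], this implies that the complex exponential field is quasiminimal.

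The conjecture is known when $X=\mathbb C^n$ [BM, AKM], when $X$ is a curve [MM], and when $V=X\times W$ with $X$ linear [G]. In all three cases
$$\dim X_Q+\dim W_Q\ge\dim Q\quad\text{for all }Q.\tag{1.1}$$
We call $V$ *fibrewise rotund* if (1.1) holds. For a product this is the same as rotundity.

### 1.3. Main Results

We call $Q$ *square* if $\dim V_Q=\dim Q$. We call $V$ *simple* if only $0$ and $\mathbb Q^n$ are square.

**Definition 1.1.** The variety $V$ has a *twisted cylinder* if, for some square $Q\subset Q'$, the space of translations preserving a component of the generic fibre of $X_{Q'}\to X_Q$ varies with the fibre.

The model example is the surface $z_3=z_1z_2$ over the $z_1$-axis. There are no twisted cylinders if $V$ is simple. There are also none if every $X_Q$ is either linear or not covered by lines.

**Theorem 1.1.** *Let $V$ be free, fibrewise rotund and without twisted cylinders. Then $V\cap\Gamma$ is Zariski dense in $V$.*

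**Theorem 1.2.** (1) *For all $n,D$ there is $H$ with the following property. Let $\deg V\le D$. Suppose that every $Q\neq0$ spanned by integer vectors of norm at most $H$ satisfies (1.1), $\dim X_Q>0$, and, if $Q\ne\mathbb Q^n$, $\dim V_Q>\dim Q$. Then every polynomial of degree at most $D$ that vanishes on $V\cap\Gamma$ vanishes on $V$.*

(2) *Let $V$ be simple, additively free and fibrewise rotund. There is $\gamma>0$ such that, for large $R$, at least $R^\gamma$ points of $V\cap\Gamma$ with $|z|\le R$ lie outside any given proper subvariety.*

Taking $X$ affine in (1) gives a purely algebraic statement.

**Corollary 1.1.** *Let $W\subset T$ be irreducible of degree at most $D$, and let $T'$ be a subtorus of complementary dimension. Suppose that $\dim T'_Q>0$ and $\dim T'_Q+\dim W_Q>\dim Q$ for all proper nonzero $Q$ spanned by integer vectors of norm at most $H(n,D)$. Then every coset of $T'$ meets $W$.*

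For geometrically non-degenerate $W$, a theorem of this kind is due to Dill and Gallinaro [DG].

We do not prove the full conjecture, or quasiminimality. Besides twisted cylinders, we leave open the rotund varieties that violate (1.1), such as $\{z_2=iz_1,\ w_1=z_3,\ w_2=z_4,\ w_3+w_4=1\}$.

### 1.4. The Method

In §3 we find a weighted limit of $X$ at infinity that still satisfies (1.1). In §4 we show that this limit has positive density of intersection with the tropical variety of the limit of $W$. For linear $X$ this density is Kazarnovskii's pseudovolume. In §5 we turn tropical intersections into exact solutions, one scale at a time. In §6 we pass from simple varieties to general ones.

Several ideas are borrowed. Lemma 3.1 imitates Langton's semistable reduction, and §4 is modelled on the Fulton–Hansen theorem [FH]. For tropical currents see [Ba]. The auxiliary polynomial in §5.4 is of the kind used to bound greatest common divisors [CZ, NWY], and the comparison of masses follows Demailly [D]. The counting in §6.2 follows the strategy of Pila and Zannier.

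## 2. Consequences of Ax's Theorem

Put $\omega_m=d\log w^m-dz_m$. Ax's theorem [Ax] concerns germs $z_1,\dots,z_n$ that are $\mathbb Q$-linearly independent modulo constants. It says that the transcendence degree of $(z,e^z)$ is at least $n$ plus the rank of $dz$. It holds in any differential field of characteristic zero.

**Lemma 2.1.** *On an irreducible variety $U$ mapping to $\mathbb C^n\times T$, the forms $\omega_m$ have generic rank $\min_Q(\dim U_Q+n-\dim Q)$.*

*Proof.* The upper bound is clear. Replace $U$ by its image. Let $e$ be the dimension of a general leaf of the kernel of the forms, and let $Q$ consist of the $m$ for which $z_m$ is constant on it. The leaf lies in a fibre of $U\to U_Q$. By Ax's theorem this fibre has dimension at least $e+n-\dim Q$. ∎

In particular, if $Q$ is minimal with $\dim U_Q<\dim Q$, then the $\omega_m$ with $m\in Q$ span the generic cotangent space of $U_Q$.

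Split the coordinates into blocks and let $W=\prod W_b$. Call $Q$ *graded* if it is a sum of subspaces of the blocks. We identify $T_wW$ with a subspace of $\mathbb C^n$.

**Lemma 2.2.** *Let $L$ be a linear subspace. Then $L+T_wW=\mathbb C^n$ for generic $w$ if and only if $\dim L_Q+\dim W_Q\ge\dim Q$ for all graded $Q$.*

*Proof.* Apply Lemma 2.1 to the product of $W_b$ with the intersection of $L$ and the block. This gives
$$\dim(L+T_{w_b}W_b)=\min_\Lambda\big(\dim(L+\Lambda)+\dim(W_b/\exp\Lambda)\big),$$
where $\Lambda$ runs over the rational subspaces of the block. Use this formula for each block in turn, starting with the last. ∎

The same proof works if $W_b$ is a generic fibre depending on the coordinates of the earlier blocks.

**Lemma 2.3.** *There is a dense open $M\subset W$ on which every projection $M\to W_Q$ has equidimensional fibres.*

*Proof.* We use Zilber's weak theorem on intersections with tori, in the form given in [Ki]. For a bounded family of varieties, the atypical components of their intersections with cosets lie in cosets of finitely many proper subtori.

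Iterating it gives a finite list of subtori $J$, including $T$, with the following property. Every component of $W\cap aT'$ is a typical intersection inside a coset of some $J$. Choose $M$ so that all fibres of $M\to T/J$ have the generic dimension $e_J$. A component meeting $M$ then has dimension at most $e_J-\dim J/(J\cap T')$. This does not exceed the generic fibre dimension of $W\to T/T'$. ∎

## 3. Degenerations at Infinity

### 3.1. Gauges

Let $W=\prod W_b$ be defined over $\mathbb C$. Let $X$ be irreducible of dimension $k=\operatorname{codim}W$, over an algebraically closed extension of $\mathbb C$. Call $X$ *transversal* if its generic tangent space is complementary to the generic $T_wW$. By Lemma 2.2 this is condition (1.1).

A *gauge* $a$ is given by a rational basis of each block and a real weight for each basis vector. We extend it to the nonzero vectors of each block by taking the largest weight that occurs. Gauges form a complete metric space for the supremum distance.

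Let $K$ be a Hahn field in $R^{-1}$ with real exponents, and let $X$ be defined over $K$.

- $B_a=\{z:\deg z_m\le a(m)\}$, and $\operatorname{in}_aX$ is the reduction of $X\cap B_a$.
- The weights define a flag in each block. The variety $\operatorname{in}_aW$ is the product of components of very general fibres of the successive projections. It has finer blocks.
- The gauge is *good* for $X$ if some component of $\operatorname{in}_aX$ is transversal to $\operatorname{in}_aW$. Equivalently, that component is transversal to $\operatorname{gr}T_wW$.

The cycle $\operatorname{in}_aX$ is defined by the leading part of the Chow form of $X$. This gives three facts.

**(G1)** If $b$ is good for a component of $\operatorname{in}_aX$, taken with the trivial valuation, then $a+\varepsilon b$ is good for $X$ for small $\varepsilon>0$.

**(G2)** Good gauges form a closed set. Indeed, for $a'$ near $a$ the cycle $\operatorname{in}_{a'}X$ is a further degeneration of $\operatorname{in}_aX$, and an isolated intersection with an affine subspace persists under deformation.

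**(G3)** If a trivially valued variety has a positive good gauge, it has one with $\max b\le C\min b$. Here $C>1$ depends only on $n$ and the degree, since the weights matter only through finitely many linear inequalities.

**Lemma 3.1.** *If $z^0$ is a smooth point of $X$ with transversal tangent space $L$, then $X-z^0$ has a good gauge.*

*Proof.* Let $v(a)\ge0$ be the valuation of the determinant of
$$L\cap B_a\to B_a/(T_wW\cap B_a),$$
with $w$ generic. The function $v$ is Lipschitz, and it vanishes exactly at the gauges good for $L$.

If $v(a)>0$, Lemma 2.2 gives a graded $Q$ with $\dim(\operatorname{in}_aL)_Q<\operatorname{codim}(\operatorname{in}_aW)_Q$. Lowering the weights on $Q$ by a small $\varepsilon$ lowers $v$ by $\varepsilon$ times the difference of these two integers. By Ekeland's variational principle, $v$ has a zero. After subtracting a large constant from this gauge, $X-z^0$ and $L$ have the same reduction. ∎

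### 3.2. Existence of Positive Gauges

**Proposition 3.1.** *A transversal variety over a trivially valued field has a positive good gauge.*

*Proof.* Let $L_0$ be the space of translations preserving $X$. We use descending induction on $\dim L_0$, for all block decompositions and ground fields at once.

Let $N=(T_wW)^\perp$ for generic $w$, with basis $\lambda_1,\dots,\lambda_k$. Enlarge the residue field, and choose $z^0\in X(K)$ with $\lambda_i(z^0)=c_iR$, where the $c_i$ are new independent constants. Let $a_0$ be good for $X-z^0$.

Order the gauges good for $X-z^0$ by setting $a\preceq a'$ if $\max(a'-a)\le C\min(a'-a)$. Fix a large $A$. Among the $a\succeq a_0$ with $\min(a-a_0)\le A$, every chain is Cauchy. By (G2) there is a maximal element $a$.

If $\min(a-a_0)=A$, then $a$ is positive and $z^0\in B_a$, so we are done. Otherwise let $X'$ be a transversal component of $\operatorname{in}_a(X-z^0)$. By (G1) and (G3) it has no positive good gauge. By induction its space of translations is exactly $\operatorname{gr}L_0$.

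Let $\partial=R\,d/dR$. We claim that $\partial z^0\in B_a+L_0$. If not, choose $\ell\in L_0\otimes K$ minimizing the $a$-norm of $\partial z^0-\ell$. The derivation $\partial+\partial_\ell$ preserves the ideal of $X$. In the coordinates $R^{-a_i}(z_i-z^0_i)$ it is a derivation of norm at most one plus a constant vector field of larger norm. The leading part of that field preserves $X'$ and does not lie in $\operatorname{gr}L_0$. This contradiction proves the claim.

The claim holds term by term. After a constant translation of $X$ we therefore have $z^0\in B_a+L_0$, so $a$ is good for $X$. Every nonzero $\lambda\in N\cap L_0^\perp$ has $\deg\lambda(z^0)=1$, and hence has positive weight. These weights are the same for all generic $w$.

Since $X'$ is transversal, a dimension count gives
$$\operatorname{gr}N\cap(\operatorname{gr}L_0)^\perp=\operatorname{gr}(N\cap L_0^\perp).$$
So this space involves only coordinates of positive weight.

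Now raise the nonpositive weights to small positive numbers, keeping the order of all weights. This changes neither $\operatorname{gr}N$ nor $\operatorname{gr}L_0$. The new reduction contains a translate of $\pi(X')+\operatorname{gr}L_0$, where $\pi$ annihilates the raised coordinates. No nonzero element of $\operatorname{gr}N$ vanishes on the tangent space of this variety. The new gauge is therefore good. ∎

The argument with a maximal gauge now shows that a transversal variety over any field with a real valuation has a good gauge. Its weights can be taken in the divisible value group, because in a fixed basis the good weights form a polyhedral set defined over that group.

Let ${}^*\mathbb C$ be a nonprincipal ultrapower of $\mathbb C$ over $\mathbb N$. The symbols $O$ and $o$ refer to limited and infinitesimal factors, and $a\ll b$ means $a=o(b)$.

**Corollary 3.1.** *Let there be one block. Let $X$ be transversal and defined over an algebraically closed $K_0\subset{}^*\mathbb C$ of finite transcendence degree over $\mathbb C$. Let $\rho$ exceed the moduli of all elements of $K_0$. Then there are a basis of $\mathbb Z^n$, a partition of it into blocks, and numbers*
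$$\rho\le R_1\ll\dots\ll R_s\le\rho^{O(1)}$$
*with the following property. After dividing block $j$ by $R_j$, the standard part of $X$ has a component $X^\infty$ transversal to the product $W_1\times\dots\times W_s$ of the successive fibres of $W$.*

*Proof.* Apply Proposition 3.1 with $R=\rho$ and integer weights at least $2$. The natural valuation of $K_0$ has finite rank. Apply the preceding remark to its rank one quotients in turn, and multiply the scaling factors. Transversality is unchanged by scaling a block, so the factors may be taken positive. ∎

## 4. Intersections with Tropical Varieties

### 4.1. A Theorem of Fulton–Hansen Type

Let $X\subset\mathbb C^n$ be transversal to $W$. Let $F$ be the tropical fan of $W$, whose support is the limit of $\varepsilon\log|W|$. Call a maximal cone $\sigma$ of $F$ *transversal* if $X\to\mathbb C^n/\sigma_{\mathbb C}$ is dominant.

**Theorem 4.1.** *Every dense Zariski open $X^\circ\subset X$ contains a point $z$ with $\operatorname{Re}z$ in a closed transversal cone.*

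**Lemma 4.1.** *Let $M$ be smooth of dimension $e$. Let $g:M\to\mathbb C^p$ be algebraic with fibres of dimension at most $e-q$, and let $D$ be a closed polydisc. Then $H^i_c(g^{-1}D)=0$ for $i>2e-q$, and $H^i_{g^{-1}D}(M)=0$ for $i<q$.*

*Proof.* The complex $Rg_!\mathbb C$ lies in perverse degrees at most $2e-q$. Apply the vanishing theorem on Stein manifolds [KS, §10.3] to open polydiscs shrinking to $D$. The second assertion is Poincaré dual to the first. ∎

*Proof of Theorem 4.1.* Take a smooth $M\subset W$ as in Lemma 2.3, and put $e=\dim W$. Choose a normal crossing compactification of $M$, with radial functions $r_D$ in compatible tubular neighbourhoods of the boundary divisors. Put
$$\mu=\sum_D\min(0,\log r_D)\operatorname{ord}_D(w):M\to F .$$
Then $\mu-\log|w|$ is bounded, and $\mathcal G=R\mu_!\mathbb C$ is constructible with respect to a rational fan.

*Decomposition of $\mathcal G$.* The Fourier–Sato transform [KS, §3.7] of $\mathcal G$ is constructible with respect to a complete rational fan. For a cone $\tau$ of that fan, let $K_\tau$ be the dual cone and $Q$ the span of $\tau$. The transform of $\mathbb C_{K_\tau}$ is $\mathbb C_{\tau^\circ}[\dim\tau-n]$. Hence $\mathcal G$ is a successive extension of the complexes
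$$\mathbb C_{K_\tau}\otimes E_\tau[n-\dim\tau],$$
with the term $\tau=0$ as a quotient. Here $E_\tau$ is the stalk of the transform on $\tau^\circ$. Integration over $\tau^\circ$ gives $E_\tau=R\Gamma_c(\mu^{-1}(-K_\tau))$.

*Two vanishing statements.* Since $\mathcal G$ is conic, $E_\tau$ does not change when $-K_\tau$ is translated outwards. The preimages of these translates under $\mu$ and under $\log|w|$ interleave. The latter are preimages of polydiscs under a monomial map. By Lemma 4.1, $E_\tau$ lies in degrees at most $2e-\dim W_Q$.

Shrink $X^\circ$ so that it is smooth and the finitely many maps $X^\circ\to X_Q$ are equidimensional. By the Cayley transform, $\{\operatorname{Re}z\in K_\tau\}$ is also the preimage of a closed polydisc. So the cohomology of $X^\circ$ with supports in this set vanishes below degree $\dim X_Q$.

*A nonzero Thom class.* Apply $R\operatorname{Hom}(\operatorname{Re}^{-1}(\cdot),\mathbb C_{X^\circ})$ to the decomposition. By (1.1) every term lies in degrees at least $n-2e$. The term $\tau=0$ has a one-dimensional group in that degree, and this group therefore injects into the total cohomology.

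By duality, the total group is $H^n_\Sigma(X^\circ\times M)$, where $\Sigma=\{\operatorname{Re}z=\mu(w)\}$. The injected class is the pull-back of the generator of $H^n_{\{0\}}(\mathbb R^n)$ under $\operatorname{Re}z-\mu$. Being nonzero, it pairs nontrivially with a compact relative cycle. So there is a compact $Z\subset X^\circ$ such that $\operatorname{Re}Z-F$ contains a neighbourhood of $0$.

*Exclusion of the other cones.* Let $\sigma$ be non-transversal, and let $X_\sigma\subsetneq\mathbb C^n/\sigma_{\mathbb C}$ be the closure of the image of $X$. Put $z^*=-\bar z$, and fix a general $\xi\in\mathbb R^n$. We shrink $X^\circ$ beforehand as follows.

- If $X_\sigma^*\ne X_\sigma$, remove the preimage of $X_\sigma\cap X_\sigma^*$.
- Otherwise remove the preimage of the points where $X_\sigma$ is singular or tangent to $\xi$.

In the second case, a point of $X_\sigma$ with $\operatorname{Re}z=t\xi$ gives a secant $z-z^*=2t\xi$. So in both cases $\operatorname{Re}Z$ misses $\sigma+t\xi$ for small $t>0$. Hence $\operatorname{Re}Z$ meets $\sigma+t\xi$ for a transversal $\sigma$. Let $t\to0$. ∎

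### 4.2. Positivity of the Density

Let $W=W_1\times\dots\times W_s$. Suppose that block $j$ has $r$ coordinates and weighted fan $F_j$. Let $p_\eta$ be a mollification of $\max(0,b_1,\dots,b_r)$ at scale $\eta$, and put $\varrho_\eta=\det p_\eta''$. Define
$$\Theta_{j,\eta}=\sum_{\sigma\in F_j}m_\sigma\Big(\int_\sigma\varrho_\eta(b-\operatorname{Re}z)\,db\Big)\bigwedge_m i\,dz_m\wedge d\bar z_m .$$
Here $\sigma$ runs over the maximal cones, $m_\sigma$ is the weight, $db$ is lattice measure, and $m$ runs over a basis of the lattice $\sigma^\perp$.

Up to a constant, $\Theta_{j,\eta}$ is the integral over $u$ of $(dd^cp_\eta(\operatorname{Re}(u-z)))^r$ against the closed positive tropical current of $F_j$. Let $\zeta:B\to X$ be a holomorphic chart defined on a ball. By Bedford–Taylor theory [D, Ch. III], the closed positive currents
$$S_0=1,\qquad S_j=\lim_{\eta\to0}S_{j-1}\wedge\zeta^*\Theta_{j,\eta}$$
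exist and depend continuously on $\zeta$.

**Proposition 4.1.** *Every dense Zariski open subset of $X$ contains a point of the support of the measure $S_s$.*

*Proof.* Remove the singular locus and the critical loci of the projections along transversal cones. For each face $\tau$ of such a cone, consider the points where $\{z\in X:\operatorname{Re}z\in\tau^\circ\}$ has real dimension less than $k$. Remove their Zariski closure as well.

Theorem 4.1 gives a remaining point with $\operatorname{Re}z\in\tau^\circ$, where $\tau$ is a face of a transversal $\sigma$. Near it, the $k$-manifold $\{\operatorname{Re}z\in\operatorname{span}\sigma\}$ lies in $\{\operatorname{Re}z\in\operatorname{span}\tau\}$. So modulo $\tau_{\mathbb C}$, the tangent space of $X$ is the complexification of a real subspace $N$ complementary to $\sigma$.

Rescale at this point. The rescaled measures converge to the measure of the tangent space and the star of $\tau$. By the formula for $\Theta$, this is Lebesgue measure on $iN$ times the stable intersection number of $N$ with the star. By balancing, that number can be computed with any general translate of $N$. Some translate meets $\sigma^\circ$, so the number is positive. ∎

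## 5. Simple Varieties

### 5.1. Notation and the Inductive Statement

In this section integers, rational subspaces, test functions and the constants $C,c,\varepsilon,\eta$ are standard. Internal measures of limited mass are identified with their Loeb measures.

Let $V$ be simple, additively free and fibrewise rotund, and defined over a countable algebraically closed field $\Bbbk\subset{}^*\mathbb C$. Let $\rho$ exceed the moduli of all numbers algebraic over $\mathbb C\Bbbk$. Apply Corollary 3.1, after embedding a field of definition of $W$ into $\mathbb C$.

- $Q_j$ is the span of the first $j$ blocks, and $V_j$ is the image of $V$ in $X\times T_{Q_j}$. Put $R_0=\log\rho$.
- $c_j=\operatorname{codim}W_j$, $\ d_j=\dim V_j-\dim Q_j$, and $\nu_j=R_1^{c_1}\cdots R_j^{c_j}$.
- $I$ is a set of $k$ coordinates independent on $X^\infty$, with $c_j$ of them in block $j$. It exists by transversality and Laplace expansion.
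- $z:B\to X$ is a branch with $z_i=R_jx_i$ for $i\in I$ in block $j$. Its rescaled standard part is a chart $\zeta$ of $X^\infty$. Such branches exist away from a proper subvariety of $X^\infty$. By Proposition 4.1 we may assume $S_s\ne0$.
- $\delta=we^{-z}$, and $Y_j$ is the set of points of $V_j$ over $B$ with $\delta_{Q_j}=1$.

A *list* is a finite set of nonzero regular functions $P\in\Bbbk[V_i]$ with $i\le j$. Put $y_P=\log|P|/R_i$. We remove the zeros of the list from $Y_j$ and put $\beta=dd^c(|x|^2+|y|^2)$. A *compact part* of $Y_j$ is the preimage of a standard compact set under $(x,y)$. By Lemma 2.1, $Y_j$ is smooth of dimension $d_j$ once the list is large enough.

**Proposition 5.1.** *For $0\le j\le s$ the following hold.*

$(A_j)$ *For every large enough list, compact parts of $Y_j$ have $\beta$-volume $O(\nu_j)$.*

$(B_j)$ *There are $c>0$ and constants $C_P$ with the following property. For every list and every strongly positive test form $\gamma$ on $B$, the integral of $\gamma$ over $Y_j\cap\{|y_P|\le C_P\text{ for all }P\text{ in the list}\}$ is at least $\nu_j(c\langle S_j,\gamma\rangle-o(1))$.*

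We call a point *typical* if $|y_P|\le C_P$ for all $P$, allowing the $C_P$ to be increased by one. Typical points are generic over $\Bbbk$. For $j=s$, saturation gives the following.

**Corollary 5.1.** *$V\cap\Gamma$ contains an internal set of at least $c\nu_s$ typical points, for some $c>0$.*

We prove Proposition 5.1 by induction. Statement $(A_0)$ is the Chern–Levine–Nirenberg inequality, abbreviated CLN. For $(B_0)$, use the minimal polynomial of $P$ over $\Bbbk[z_I]$. Its nonzero coefficients have size $\rho^{O(1)}$ outside a set of infinitesimal volume.

Now assume both statements for $j-1$. Write
$$Y=Y_{j-1},\quad R=R_j,\quad R_-=R_{j-1},\quad \nu=\nu_j.$$
Let $r$ be the size of block $j$ and put $f=r-c_j$. Fix $\Lambda$ with $R_-\ll\Lambda\ll R$.

### 5.2. Three Estimates

**Lemma 5.1.** *Let $Z$ be a fibre of $\delta_{Q_i}$ in $V_i$ over $B$. Let $P$ be a Laurent polynomial in $w$ and $e^z$ with coefficients polynomial in $z$. Then $\int_Z|\nabla\log|P||\le\rho^{O(1)}$ in the $x$-metric, omitting the components on which $P$ vanishes.*

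*Proof.* Cut $Z$ according to the integer parts of $\operatorname{Im}z$. This gives $\rho^{O(1)}$ pieces from one family definable in $\mathbb R_{\rm an,exp}$. By Crofton's formula, the level sets of $\arg P$ have bounded volume on each piece. Since $|\nabla\arg P|=|\nabla\log|P||$, the coarea formula finishes the proof. ∎

**Lemma 5.2.** *Let $\phi=\sum p_\alpha e^{z_\alpha}$, where $0\ne p_\alpha\in\Bbbk[V_{j-1}]$ and the $\alpha\in Q_j\cap\mathbb Z^n$ are distinct modulo $Q_{j-1}$. For a large enough list, the set*
$$|\phi|<e^{-\varepsilon\Lambda}\max|e^{z_\alpha}|$$
*has $x$-volume at most $e^{-\varepsilon'\Lambda}$ in each compact part of $Y$, for some $\varepsilon'>0$.*

*Proof.* Consider the foliation of $V_{j-1}$ by the fibres of $\delta_{Q_{j-1}}$.

First, no $z_m$ with $m\ne0$ is a first integral. For $j=1$ this is additive freeness. For $j>1$, the forms $\omega$ would be dependent on a general level set of $z_m$. Lemma 2.1 would then give $0\ne Q\subset Q_{j-1}$ with $\dim V_Q\le\dim Q$, contrary to simplicity.

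Next, the terms of $\phi$ are linearly independent on a general leaf. Otherwise, lift the leaf by the exponentials of block $j$. Its Zariski closure $U$ has dimension less than $\dim Q_j+d_{j-1}$, so the forms $\omega$ are dependent on $U$. For a minimal $Q$ with $\dim U_Q<\dim Q$, Lemma 2.1 shows that $z_Q$ is constant on the leaf. This contradicts the first step.

So some generalized Wronskian of the terms along the leaves equals $P\prod e^{z_\alpha}$, with $P\ne0$ in $\Bbbk(V_{j-1})$. Hence some derivative of $\phi$ of bounded order is at least $e^{-O(R_-)}\max|e^{z_\alpha}|$. On the set in question, $\phi$ or one of these derivatives therefore has logarithmic gradient at least $e^{2\varepsilon'\Lambda}$. Apply Lemma 5.1. ∎

Let $\mathcal V\to Y$ be the pull-back of $V_j$, with its $f$-dimensional fibres compactified. Call a closed positive $(1,1)$-current on $\mathcal V$ *admissible* if it equals $\omega+dd^cg$, where:

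- $\omega$ is a nonnegative combination of Fubini–Study forms, pulled back by monomial maps in the variables of block $j$;
- $g=O(R)$ is continuous.

We choose the compactification so that the monomial maps in use are regular.

**Lemma 5.3.** *For a large enough list and admissible $\alpha_1,\dots,\alpha_l$, the $\beta$-mass of $\alpha_1\wedge\dots\wedge\alpha_l$ over a compact part of $Y$ is $O(\nu_{j-1}R^{l-f})$.*

*Proof.* Use a Segre embedding and a fibrewise finite linear projection to $\mathbb P^f$. Then each $\alpha_i$ is dominated by a positive current $C\omega'+dd^cg_i$, where $\omega'$ comes from $\mathbb P^f$ and $g_i=O(R)$. Stokes' formula replaces each factor by $C\omega'+O(R)\beta$, over a larger compact part. Only the terms with exactly $f$ factors $\omega'$ survive. Apply $(A_{j-1})$. ∎

By Stokes' formula, Lemma 5.3 also gives the following rule.

**(S)** Changing the potentials of $r$ admissible currents by $O(L)$ changes the integral of their product against a test form by $O(\nu L/R)$.

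### 5.3. Approximate Solutions

Let $t\in\mathbb P^r$ be the part of $\delta$ in block $j$, and let $\omega_t$ be the pull-back of the Fubini–Study form. Put $u=\log(|t-1|/\|(1,t)\|)$. Let $u_\Lambda$ be a regularized maximum of $u$ and $-\Lambda$, and put $\alpha=\omega_t+dd^cu_\Lambda$.

The form $\alpha$ is admissible. Its power $\alpha^r$ is a smooth average of fibres of $t$ with $|t-1|=O(e^{-\Lambda})$.

**Lemma 5.4.** *Let $\chi(y)\geq0$ be a cutoff equal to $1$ at typical points, and let $\gamma$ be a strongly positive test form. Then*
$$\int\chi\,\alpha^r\wedge\gamma\ge\nu\big(c'\langle S_j,\gamma\rangle-o(1)\big),$$
*where $c'>0$ does not depend on the list.*

*Proof.* By (S), we may replace $\alpha$ by $dd^c(R\,p_\eta(\log|t|/R))$ at a cost $O(\eta\nu)$. The new integrand is positive. Restrict it to the region where $\log|w|/R$ lies in a compact subset of the interior of a maximal cone $\sigma$ of $F_j$.

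Over typical points, the coefficients of the fibre have size $e^{O(R_-)}$. So in this region the fibre is exponentially close to a union of cosets $\{w^m=a_m,\ m\in\sigma^\perp\}$ of total multiplicity at least $m_\sigma$. Here the $a_m$ are algebraic functions on $V_{j-1}$ with $\log|a_m|=O(R_-)$. By CLN and Cauchy–Schwarz, $d\log a_m$ is negligible in the integral compared with $dz_m$.

Integration along these cosets gives a positive constant times $R^{c_j}\zeta^*\Theta_{j,\eta}$, as the compact subsets exhaust the cones. Apply $(B_{j-1})$ and let $\eta\to0$. ∎

Put $\gamma_0=(dd^c|x|^2)^{d_j}$. Let $\mathfrak m$ be the measure $\nu^{-1}\alpha^r\wedge\gamma_0$, restricted to the points lying over typical points of $Y$. Since there are only countably many lists, the bound of Lemma 5.4 holds for this restriction.

### 5.4. A Schanuel Inequality for Almost All Points

Let $\operatorname{val}(a)$ be the class of $-\log|a|/\Lambda$ in ${}^*\mathbb R$ modulo infinitesimals. Over a typical point of $Y$, this valuation is trivial on $\Bbbk(V_{j-1})$. For a point $v$ put
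$$Q(v)=\{m\in Q_j:\operatorname{val}w^m=0\}.$$
Let $U(v)$ be the locus over $\Bbbk$ of the residue of $(z,w_{Q(v)})$.

**Proposition 5.2.** *For $\mathfrak m$-almost all $v$, we have $\dim U(v)_Q\ge\dim Q$ for all $Q\subset Q(v)$.*

*Proof.* Suppose not. By countability there are an internal set $E$ with $\mathfrak m(E)>0$, a subspace $Q$ and a variety $U$ with the following properties. On $E$ we have $U(v)_Q=U$, and $Q$ is minimal with $\dim U<\dim Q$.

Let $P$ be a system of generators of the ideal of $U$, of degree at most $D_0$ in $w_Q$. By saturation, $\|P\|\le e^{-\varepsilon\Lambda}$ on $E$ for some $\varepsilon\in(0,1]$. Fix a large integer $M$.

*Step 1: an auxiliary polynomial.* Let $Z$ be the image of $V_{j-1}$ under $(z_Q,w_{Q\cap Q_{j-1}})$. The remaining $e$ characters of $Q$ embed $U$ in $Z\times(\mathbb C\setminus0)^e$, and $U$ dominates $Z$.

The forms $\omega_m$ with $m\in Q$ define a foliation of this product, of dimension $\kappa=\dim Z+e-\dim Q$. The generic fibre of $U\to Z$ has dimension at most $e-\kappa-1$.

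Polynomials of degree at most $D$ in the $e$ characters form a space of dimension at least $D^e/e!$ over $\Bbbk(Z)$. Filter this space by the order of vanishing along the leaves at the generic point of $U$. Order $MD$ imposes at most $C(MD)^\kappa D^{e-\kappa-1}$ conditions. So for large $D$ there is a nonzero polynomial vanishing to this order.

Clear its denominators and evaluate it at $(z,e^z)_Q$. This gives a function $\phi$ on $Y$ as in Lemma 5.2. Put
$$g=\max\Big(\log\frac{|\phi|}{\|(e^{z_\alpha})_\alpha\|}-CR_-,\ -\Lambda\Big)\le0,\qquad\lambda=\frac{\Lambda}{MD}.$$

*Step 2: a neighbourhood on which $\phi$ is small.* Put
$$h=\frac2\varepsilon\Big(\log\frac{\|P\|}{\|(1,w_Q)\|^{D_0}}-C\log\rho\Big)\le0,\qquad \Omega=\omega_t+\frac{2D_0}\varepsilon\,dd^c\log\|(1,w_Q)\|.$$
For $L\in\{\lambda,\Lambda\}$, put $G_L=\max(u_L,h)$ and $A_L=\Omega+dd^cG_L$. These currents are admissible, and $A_\Lambda\ge\alpha$ near $E$. Let $O$ be the union of the components of $\{G_\lambda<3-\lambda\}$ that meet $E$.

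By minimality of $Q$, the forms $dP$ and $\omega_m$ span the ambient cotangent space at the generic point of $U$. So near a point of $E$, the map $(P,\delta_Q)$ determines $(z,\log w)_Q$ with Lipschitz constant $e^{o(\Lambda)}$. By connectedness, on each component of $O$ these coordinates stay within $e^{-\varepsilon\lambda/3}$ of their values at a point of $E$.

The corresponding points $(z,e^z)_Q$ lie on one local leaf. At the point of $E$, the derivatives of $\phi$ along this leaf of order less than $MD$ are at most $e^{-\varepsilon\Lambda/2}$. Taylor's formula gives
$$g\le-\varepsilon\Lambda/4\quad\text{on }O.\tag{5.1}$$

*Step 3: comparison of masses.* Choose a cutoff $\chi_0(x,y)$ that equals $1$ near $E$ and does not depend on $M$. Enlarge the list as required by Lemma 5.2. Choose a second cutoff $0\le\chi\le1$, equal to $1$ on $E$ and supported where $\chi_0=1$.

The functions $G_\Lambda$ and $G_\lambda$ agree near $\partial O$. So we may replace $G_\lambda$ by $G_\Lambda$ on $O$ alone. By (S) and (5.1),
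$$\nu\,\mathfrak m(E)\le\int_O\chi A_\lambda^r\wedge\gamma_0+o(\nu)\le\frac4{\varepsilon\Lambda}\int\chi|g|\,A_\lambda^r\wedge\gamma_0+o(\nu).\tag{5.2}$$

We first estimate the last integral with $\Omega$ in place of $A_\lambda$. For a large list, $\mathcal V\to Y$ has a relative normal crossing model. Unit vectors on $Y$ then have lifts along which $z$ and $\log w$ have derivatives at most $e^{O(R_-)}$. So the direct image of $\Omega^r\wedge\gamma_0$ has density at most $e^{O(R_-)}$ with respect to $x$-volume. Lemma 5.2 gives
$$\int\chi|g|\,\Omega^r\wedge\gamma_0=o(\Lambda\nu).$$

Put $\Xi=\sum_aA_\lambda^a\wedge\Omega^{r-1-a}\wedge\gamma_0$. By Stokes' formula, the two integrals differ by at most $(\lambda+O(1))\int|dd^c(\chi g)\wedge\Xi|$.

Let $\psi=\log\|(e^{z_\alpha})_\alpha\|$, so that $dd^c(g+\psi)\ge0$. Cauchy–Schwarz gives
$$\pm dd^c(\chi g)\le C\,dd^c\big(2\psi+\Lambda e^{g/\Lambda}\big)+O(\Lambda)\beta,$$
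with $C$ absolute. The potential in brackets is bounded by $CDR$. Integrate against $\chi_0\Xi$, and use Stokes' formula and Lemma 5.3. We obtain
$$\int|dd^c(\chi g)\wedge\Xi|\le(CD+o(1))\nu,$$
with $C$ independent of $M$.

Substituting in (5.2) gives $\mathfrak m(E)\le4C/(\varepsilon M)$. Since $M$ is arbitrary, this is a contradiction. ∎

### 5.5. Exact Solutions

*Proof of $(B_j)$.* Take $v$ outside an $\mathfrak m$-null set. By Lemma 5.1, each equation of $U(v)$ has logarithmic gradient $\rho^{O(1)}$ along the fibre of $\delta_{Q_j}$ through $v$. So the tangent space of that fibre reduces to a $d_j$-dimensional space tangent to $U(v)$ and annihilated by the forms $\omega$.

These forms have rank $\dim Q(v)$, by Proposition 5.2 and Lemma 2.1. Hence
$$\dim U(v)+\dim Q_j/Q(v)\ge\dim V_j .$$
Thus Abhyankar's inequality is an equality for $\operatorname{val}$ on $\Bbbk(V_j)$. So there is a set $J$ of $f$ coordinates in block $j$ such that $\operatorname{val}$ is the monomial valuation on $\Bbbk(V_{j-1})(w_J)$.

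This has two consequences. First, the minimal polynomial of any nonzero $P\in\Bbbk[V_j]$ over that field gives $|\log|P(v)||\le C_PR$. The constant is uniform in $v$, because there are finitely many $J$.

Second, no discriminant vanishes near $v$. So $V_j$ is a graph over the polydisc of radius $e^{-\varepsilon\Lambda}$ in the base coordinates and $\log w_J$, for every $\varepsilon>0$. Valuations are constant on this polydisc.

In this chart $\log\delta_{Q_j}$ has a maximal minor of valuation zero. For the characters in $Q(v)$ this is the rank statement above. The remaining characters are handled by the derivations in the directions of the value group, which annihilate the residue field.

By the implicit function theorem, near $v$ the fibre through $v$ is within $e^{-\Lambda/2}$ of $Y_j$, together with its derivatives. Distinct sheets stay distinct, and the nearby points of $Y_j$ are typical. Lemma 5.4 now gives $(B_j)$. ∎

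*Proof of $(A_j)$.* Include in the list a function outside whose zeros $V_j$ is smooth and $\delta_{Q_j}$ is a submersion. On a compact part of $Y_j$, the implicit function theorem then holds on balls of radius $e^{-O(R)}$. So for large $C$, every fibre with $|t-1|=O(e^{-CR})$ contains an almost isometric copy of this part.

The form $\omega_t+dd^cu_{CR}$ is admissible. By Lemma 5.3, one such fibre has volume $O(\nu)$ over a larger compact part of $Y$. Applying CLN on that fibre bounds the terms involving the new coordinates $y_P$. ∎

This proves Proposition 5.1.

## 6. Proofs of Theorems from §1

### 6.1. Theorem 1.2

If (1) fails, take an ultraproduct of counterexamples with $H\to\infty$. It is simple, additively free and fibrewise rotund, and it has no generic point on $\Gamma$. This contradicts Corollary 5.1.

For (2), $V$ is standard, so $R_j=\rho^{a_j}$ with fixed $a_j$. Also $\nu_s\ge\rho$. Apply Corollary 5.1 to every infinite $\rho$ and transfer. ∎

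### 6.2. Exponentials of Algebraic Functions

**Lemma 6.1.** *Let $V$ be as in §5. Suppose that it is not a product $X\times W$ with $X$ invariant along a nonzero vector of ${}^*\mathbb Z^n$. Let $g_1,\dots,g_l$ be algebraic functions on $X$ over $\Bbbk$, linearly independent over $\mathbb Q$ modulo $\Bbbk+\sum\mathbb Qz_i$. Then at all but $o(\nu_s)$ of the points $v$ of Corollary 5.1, the $e^{g_i}$ are algebraically independent over $\Bbbk(v)$.*

*Proof.* Here $o(\nu_s)$ is meant in the sense of Loeb measure. We use induction on $l$. Put $N=n+l$, and regard $(g_i,e^{g_i})$ as new coordinates. If the lemma fails, an internal set of $c\nu_s$ points is generic in one variety $U$ of dimension $N-1$, with $e^{g_1},\dots,e^{g_{l-1}}$ independent.

*Every $Q\subset\mathbb Q^N$ with $\dim U_Q<\dim Q$ contains $\mathbb Q^n$.* Put $Q'=Q\cap\mathbb Q^{N-1}$. Then $\dim U_{Q'}\le\dim Q'$, and $Q'\ne0$ by additive freeness. The new multiplicative coordinates are independent over all the others. So $Q'\cap\mathbb Q^n$ is nonzero and square, and simplicity gives the assertion.

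*The old coordinates $w$ take few values.* The map $(z-\log w)/2\pi i$ is generically an immersion of $U$. Cut $U$ into finitely many definable pieces on which it is a homeomorphism onto its image. Our points go to integer points of height $\rho^{O(1)}$.

We use Pila's form [P, Theorem 3.6] of the Pila–Wilkie theorem, which is uniform in families. For each $\eta>0$, these integer points lie in $O(\rho^\eta)$ blocks contained in the images. The blocks may be taken to be connected open subsets of Nash manifolds, drawn from finitely many definable families.

Lift a Nash arc in a block through one of our points. Let $Q$ consist of the $m$ for which $w^m$ is constant on the lift. Along the arc, $z-\log w$ has transcendence degree one. Ax's theorem, applied to $\log w$, shows that $(z,w)$ has transcendence degree at least $N-\dim Q$ over the constants and $z_Q$. The arc is generic in $U$, so $\dim U_Q<\dim Q$, and hence $Q\supset\mathbb Q^n$.

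Thus $(w_1,\dots,w_n)$ is locally constant on the block at each of our points. By o-minimality it takes $O(\rho^\eta)$ values at our points altogether.

*Each value is taken rarely.* Points with the same $w$ have $z$ in one coset of $2\pi i\,{}^*\mathbb Z^n$. Counting in the coordinates $z_I$, a proper subvariety of $X$ of bounded degree contains $O(\nu_s/\rho)$ such points. This suffices unless $V=X\times W$.

In that case put $\theta=1/4n$. Discard the points on the proper subvarieties $X\cap(X+2\pi im)$ with $0<|m|\le\rho^{2\theta}$. There are $O(\nu_s\rho^{-1/2})$ of them.

By simplicity and additive freeness $c_s\ge1$, so $I$ contains a coordinate $z_i$ of the last block. For it $\partial z/\partial z_i=O(1)$. Hence two remaining points that differ in no other coordinate of $I$ differ by more than $\rho^\theta$ in $z_i$.

So each value of $w$ occurs $O(\nu_s\rho^{-\theta})$ times. Taking $\eta<\theta$ gives a contradiction. ∎

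### 6.3. Theorem 1.1

Let $\Bbbk\subset\mathbb C$ be a countable algebraically closed field of definition of $V$, closed under $\exp$ and containing $\pi$. Fix a maximal chain of square subspaces.

Along this chain we construct points $b\in V_Q\cap\Gamma$ over ${}^*\mathbb C$ with the following property. Here $K$ denotes the algebraic closure of $\Bbbk(z_Q(b))$, and $\mathcal L=\Bbbk+\{z_m(b):m\in Q\}$.

$(*)$ *The point $b$ is generic over $\Bbbk$. Elements of $K$ that are $\mathbb Q$-linearly independent modulo $\mathcal L$ have exponentials algebraically independent over $\Bbbk(b)$.*

For $Q=\mathbb Q^n$, the theorem then follows by transfer.

Let $Q\subset Q'$ be consecutive in the chain, and let $V'$ be a component of the fibre of $V_{Q'}$ over $b$. For square subspaces (1.1) is an equality. So $V'$ is fibrewise rotund, and its additive projection is a component of the generic fibre of $X_{Q'}\to X_Q$. By maximality of the chain, $V'$ is simple.

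Let $\Bbbk'$ be the algebraic closure of $\Bbbk(b,\exp K)$. If some $z_m$ or $w^m$ is constant on $V'$, then simplicity forces $\dim Q'/Q=1$. This leaves three cases.

**Case 1: $V'$ is free.** Since there is no twisted cylinder, the space of translations of its additive projection is defined over $\mathbb C$. If that space contains a nonzero nonstandard integer vector, it also contains a standard one. For a product $V'$, the quotient by that direction would be square, which is impossible.

So Corollary 5.1 and Lemma 6.1 apply over $\Bbbk'$. They give $(*)$ for $Q'$.

**Case 2: the new coordinate $z$ is constant.** Its value lies in $K\setminus\mathcal L$, by freeness of $V$. Put $w=e^z$. Then $(*)$ is preserved.

**Case 3: the new coordinate $w$ is a constant $a$.** We take $z=\log a+2\pi il$, with $l\in{}^*\mathbb Z$ large and divisible by all standard integers. By saturation it is enough to show that a sum
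$$\sum p_\alpha(z)e^{g_\alpha(z)}$$
cannot vanish for all large $l\in N\,{}^*\mathbb Z$, for any standard $N$. Here $0\ne p_\alpha\in\Bbbk'[z]$, and the $g_\alpha$ are algebraic functions over $K$, distinct modulo $K+\mathbb Qz$.

Expand the $g_\alpha$ at infinity, and group the terms by the positive-power part $h$ of the exponent, modulo $\mathbb Qz$. The sum becomes $\sum f_he^h$ with Puiseux series $f_h$. These are nonzero, because exponentials of algebraic functions with nonconstant differences are linearly independent over the rational functions.

Suppose that the sum vanishes. Divide by an asymptotically largest term, with exponent $h_0$, and average over $l$. Then some $h\ne h_0$ has $\operatorname{Re}(h-h_0)=O(\log l)$, and the averages of $e^{i\operatorname{Im}(h-h_0)}$ have a non-infinitesimal upper limit in modulus.

By Boshernitzan's theorem [Bo], a Hardy field function of polynomial growth is equidistributed modulo one unless it is within $O(\log l)$ of a rational polynomial. Weyl's inequality bounds the denominators of that polynomial in terms of the average. Hence
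$$h-h_0=2\pi i\,q(l)+\text{const},$$
where $q=q_el^e+\dots+q_1l$ has coefficients in ${}^*\mathbb Q$ with standard denominators.

The leading coefficient shows that $2\pi iq_e\in K$. Its exponential is a root of unity. By $(*)$ and freeness it lies in $\Bbbk$, so $q_e\in\mathbb Q$. If $e=1$, then $h-h_0\in\mathbb Qz$, which was excluded.

If $e\ge2$, the next coefficient shows that $2\pi iq_{e-1}-eq_e\log a\in K$. Its exponential is algebraic over $\Bbbk(b)$, so by $(*)$ it lies in $\mathcal L$. Then a power of $a$ is a constant times a monomial in $w_Q$. This contradicts the freeness of $V$.

So $(*)$ holds for $Q'$ in all three cases, and the theorem is proved. ∎
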